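\documentclass{article}
\usepackage{amsfonts,amsmath,amsthm,amssymb}

\newcommand{\br}{\mathbb R}
\newcommand{\bc}{\mathbb C}
\newcommand{\e}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\def\C#1{{\mathcal{#1}}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title{\bf Global attractors of infinite dimension for the complex Ginzburg--Landau equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove that the compact global attractor of the autonomous complex Ginzburg--Landau equation in a bounded domain can have infinite topological dimension. For energy supercritical powers below the Joseph--Lundgren exponent and large dispersion, this happens for an unforced equation in a ball, and for an open set of forces in every smooth bounded domain of $\br^3$. We also show that the classical condition $p\le 1+4/d$ for uniqueness of weak solutions is sharp.
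\end{abstract}

\vspace{0.2cm}\noindent{\it 2020 Mathematics Subject Classification:} 35B41, 35Q56, 37L30, 35A02

\section{Introduction}

A dissipative equation can have a global attractor even if its solutions are not known to be unique. The attractor is then constructed by means of multivalued semiflows \cite{BV,MV}, generalized semiflows \cite{Ball} or trajectory spaces \cite{CV}. Kalita and {\L}ukaszewicz \cite{KL} showed that very weak continuity properties suffice for this purpose. They also pointed out how little the theory says about the attractor itself, in particular about its dimension and structure. The dimension matters most, since attractors are introduced in the hope of describing the long time dynamics by finitely many parameters \cite{Zelik}.

Besides the three dimensional Navier--Stokes system, the standard example of a smooth parabolic equation that requires this theory is the complex Ginzburg--Landau equation
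\begin{equation}\label{cgl}
u_t=(1+i\alpha)\Delta u+Ru-(1+i\beta)|u|^{p-1}u+g(x)\ \ \mbox{in }\Omega,\qquad u=0\ \ \mbox{on }\partial\Omega,
\end{equation}
where $\Omega\subset\br^d$ is a smooth bounded domain, $\alpha,\beta,R\in\br$ and $p>1$. Its weak solutions are global, satisfy the energy equality and have a compact global attractor $\C A\subset L^2(\Omega)$, for all values of the parameters \cite{CV,KV}. The dimension of $\C A$ is known to be finite in ranges of parameters where solutions are regular \cite{GH,DGL}. For supercritical reaction-diffusion systems finite dimension has been proved under a monotonicity assumption \cite{KSZ}, which \eqref{cgl} violates when $|\beta|$ is large.

The present paper shows that the dimension can be infinite. Let $d\ge3$, let $p$ lie strictly between $\frac{d+2}{d-2}$ and the Joseph--Lundgren exponent, and let $\alpha$ and $-\beta$ exceed a constant that depends only on $d$ and $p$. This covers every $p>5$ for $d=3$, and the cubic equation for $5\le d\le12$. We prove that $\C A$ contains homeomorphic copies of cubes of every dimension in two situations. In the first, $\Omega$ is a ball, $g=0$, and $R$ has a suitable positive value (Theorem \ref{thm:ball}). In the second, $\Omega\subset\br^3$ and $R$ are arbitrary, and $g$ belongs to a set that is open in $L^2(\Omega)$ and dense in the dual of the energy space (Theorem \ref{thm:open}). So the phenomenon occurs for polynomial nonlinearities and smooth forces, and a small change of the force does not remove it. All the cubes lie in the set of states attainable from a single point of the attractor.

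The attractors of infinite dimension known to us for autonomous parabolic problems in bounded domains come from degenerate diffusion \cite{EZ} or from nonsmooth reaction terms \cite{Valero}. We know of no earlier example that is uniformly parabolic and has a smooth dissipative nonlinearity. Singularities of Ginzburg--Landau equations were studied by Plech\'a\v c and \v Sver\'ak \cite{PS} and by Dahne and Figueras \cite{DF}. Recently Dahne and \v Sver\'ak \cite{DS} constructed two different continuations of a self-similar blow-up solution of a cubic equation in $\br^3$. Nonuniqueness by itself gives no information on the dimension. Indeed, we show by an elementary argument that uniqueness fails for every $p>1+4/d$ and every $\alpha$ once $|\beta|$ is large (Theorem \ref{thm:nonunique}). This includes $\alpha=0$, where the attractor is regular.

The proofs use forward self-similar solutions, called expanders. The idea that an unstable expander produces nonuniqueness is due to Jia and \v Sver\'ak \cite{JS}. It was carried out for the focusing heat equation in \cite{GHLL}. For that equation the oscillation of regular solutions around the singular steady state goes back to Joseph and Lundgren \cite{JL}, and expanders that start at or near this state were found in \cite{GV,SW}. Matching arguments based on this oscillation are well known, see for example \cite{CRS}. Although \eqref{cgl} has the dissipative sign, it has a singular steady state in the form of a logarithmic spiral. Our main step is to show that this state emits smooth expanders with arbitrarily many unstable modes. The linearized problem is not self-adjoint and Sturm theory is not available, so we count the modes through an exact recurrence for a determinant.

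We do not settle the dimension of $\C A$ for $1+\frac4d<p\le\frac{d+2}{d-2}$, in particular for the cubic equation in three dimensions.

The article is organized as follows. Section \ref{sec:theory} gives a criterion for infinite dimension in terms of one singular solution. Section \ref{sec:app} verifies it for the two problems described above and treats the uniqueness threshold.

\section{Attainability sets of singular states}\label{sec:theory}

We write
$$a=1+i\alpha,\qquad f(u)=-(1+i\beta)|u|^{p-1}u,\qquad m=\frac2{p-1},\qquad D=r\frac{d}{dr}.$$
We identify $\bc$ with $\br^2$. Linear means real linear, and $f'$ is the real derivative. We set $H=L^2(\Omega)$ and $V=H^1_0(\Omega)\cap L^{p+1}(\Omega)$, and always assume that $g\in L^q(\Omega)$ with $q\ge2$ and $q>d/2$. We place the origin in $\Omega$ and fix a real $\chi\in C_c^\infty(\Omega)$ equal to $1$ near the origin. An $N$-cube is a homeomorphic image of $[0,1]^N$.

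\subsection{Weak solutions and the global attractor}

\begin{definition}
A weak solution is a function $u\in L^2_{loc}([0,\infty);H_0^1(\Omega))\cap L^{p+1}_{loc}([0,\infty);L^{p+1}(\Omega))$ that satisfies \eqref{cgl} in distributions.
\end{definition}

We use the following known facts \cite{CV,KV}. Every weak solution is continuous in $H$ and satisfies
\begin{equation}\label{energy}
\frac12\frac d{dt}\|u\|_H^2+\|\nabla u\|_H^2+\|u\|_{L^{p+1}}^{p+1}=R\|u\|_H^2+\re\int_\Omega g\bar u\,dx.
\end{equation}
At least one weak solution starts from each $u_0\in H$. The sets $G(t,u_0)$ of their values at time $t$ form a strict multivalued semiflow, that is, $G(t+s,u_0)=G(t,G(s,u_0))$. It has a global attractor $\C A$, a compact invariant set such that $\mathrm{dist}_H(G(t,B),\C A)\to0$ for every bounded $B\subset H$.

\begin{definition}
A function $W\in V$ is a relative equilibrium if $e^{ict}W$ is a weak solution for some $c\in\br$, where $c=0$ unless $g=0$.
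\end{definition}

\begin{lemma}\label{lem:inside}
Let $W$ be a relative equilibrium and $0<T\le t$. Then $G(t,W)\subset\C A$, and $G(t,W)$ contains an isometric copy of $G(T,W)$.
\end{lemma}
\begin{proof}
The set $B=\{e^{ics}W:s\in\br\}$ is bounded and $W\in G(s,B)$ for all $s\geq 0$. Hence $G(t,W)\subset G(t+s,B)$, and we let $s\to\infty$. Moreover $G(t,W)\supset G(T,e^{ic(t-T)}W)=e^{ic(t-T)}G(T,W)$.
\end{proof}

\subsection{Expanders and their behavior at infinity}

For $\omega\in\br$ put
$$\mu=-m+i\omega,\qquad b=d-2-2m,\qquad Q=\mu(\mu+d-2).$$
The function $S(t,x)=t^{\mu/2}\Phi(|x|/\sqrt t)$ solves $S_t=a\Delta S+f(S)$ in $\br^d$ if and only if
\begin{equation}\label{profile}
a\Big(\Phi''+\frac{d-1}r\Phi'\Big)+\frac12(r\Phi'-\mu\Phi)+f(\Phi)=0.
\end{equation}

\begin{definition}
We call $S$ an expander with trace $A|x|^\mu$ if $\Phi\in C^2[0,\infty)$ solves \eqref{profile}, $\Phi'(0)=0$, and $r^{-\mu}\Phi(r)\to A\in\bc$ as $r\to\infty$. An unstable mode of $S$ with exponent $\sigma\ge1$ is a nonzero classical solution $\psi=t^{\sigma+\mu/2}\Psi(|x|/\sqrt t)$ of $\psi_t=a\Delta\psi+f'(S)\psi$ such that $\Psi$ decays faster than every power of $r$.
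\end{definition}

For $v=r^{-\mu}\Phi$ equation \eqref{profile} reads $D^2v+(b+2i\omega+\frac{r^2}{2a})Dv=-Qv-f(v)/a$. The next lemma describes equations of this form at infinity. It is essential that part (i) allows $\re a=0$.

\begin{lemma}\label{lem:far}
Let $a,c\in\bc$, $a\neq0$, and let $h(r)=c+r^2/(2a)$ satisfy $\re h\ge0$ for $r\ge r_*$. Let $F(r,v)$ be continuous and locally Lipschitz in $v$, uniformly in $r\ge1$, with $F(r,0)=0$. Consider the equation $D^2v+hDv=F(r,v)$.
\begin{itemize}
\item[(i)] For every $M$ there are $r_M$ and $C$ with the following property. If $r_0\ge r_M$ and $\delta=|v(r_0)|+|v'(r_0)|\le M$, then $v$ exists on $[r_0,\infty)$, has a limit $v(\infty)$, and
$$|v(r)|+|v'(r)|\le C\delta,\qquad |v(r)-v(r_0)|\le C\delta/r_0\qquad(r\ge r_0).$$
The constants depend only on $M$, $r_*$, the Lipschitz constants and bounds for $|c|$, $|a|^{\pm1}$.
\item[(ii)] Let $\re a>0$ and let $v$ be a bounded solution. Then $Dv=O(r^{-2})$. If $F(r,v(r))\to F_\infty$, then $r^2Dv\to2aF_\infty$. If $v(\infty)=0$, then $v$ decays faster than every power.
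\end{itemize}
\end{lemma}
\begin{proof}
(i) Let $y=v+rv'/h$. For large $r$ we have $|y-v|\le C|v'|/r$, and
$$Dy=\frac Fh-\frac{Dh}{h^2}\,Dv,\qquad v''+\frac{1+h}r\,v'=\frac F{r^2}.$$
As long as $|v|\le4M$, these identities and $\re h\ge0$ bound both $|y'|$ and the upper derivative of $|v'|$ by $Cr^{-2}(|y|+|v'|)$. Gronwall's lemma gives the assertions when $r_M$ is large.

(ii) We have
$$Dv(r)=(r_0/r)^ce^{(r_0^2-r^2)/4a}Dv(r_0)+\int_{r_0}^r(s/r)^ce^{(s^2-r^2)/4a}F(s,v(s))\,\frac{ds}s.$$
This gives the limit of $r^2Dv$. It also shows that $v=O(r^{-n})$ implies $Dv=O(r^{-n-2})$. If $v(\infty)=0$, integration yields $v=O(r^{-n-2})$, and we iterate.
\end{proof}

By (i), in any family of such equations with uniform constants, boundedness of $|v|+|v'|$ is an open condition, and $v(\infty)$ depends continuously on the Cauchy data and on the coefficients. If $F$ is linear, every solution has a limit. By (ii), an expander satisfies
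$$|S|\le C\varrho^{-m},\qquad|\nabla S|\le C\varrho^{-m-1},\qquad\mbox{where }\ \varrho=|x|+\sqrt t.$$

\subsection{From expanders to weak solutions in a bounded domain}

In this subsection $p>1+4/d$, that is, $m<d/2$. Let $\C Hh(t)=\int_0^te^{(t-s)a\Delta}h(s)\,ds$ in $\br^d$. Let $\C H_\Omega h$ be the same expression for the Dirichlet Laplacian $\Delta_\Omega$ and $h|_\Omega$, extended by zero. Both heat kernels are bounded in modulus by $Ct^{-d/2}e^{-|x-y|^2/Ct}$, see \cite[Section 3.4]{Davies}. Hence, for $\e\ge0$,
\begin{align}
|\phi|\le(|x|+\e)^{-\gamma}\ &\Longrightarrow\ |e^{ta\Delta}\phi|+|e^{ta\Delta_\Omega}\phi|\le C(\varrho+\e)^{-\gamma},&&0\le\gamma<d,\label{heat1}\\
|h|\le\varrho^{-\gamma}\ &\Longrightarrow\ |\C Hh|+\sqrt t\,|\nabla\C Hh|+|\C H_\Omega h|\le Ct\varrho^{-\gamma},&&0\le\gamma<d+2.\label{heat2}
\end{align}
To see this, scale the Gaussian bounds to $t=1$. The singularities at the origin are integrable, and convolution with a Gaussian preserves the weight $(1+|x|)^{-\gamma}$.

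Fix an expander $S$ and put $\C V=f'(S)$, so that $|\C V|\le C\varrho^{-2}$. For $\delta>0$ let $X_T$ be the space of continuous functions on $(0,T]\times\br^d$ with finite norm
$$\|w\|_T=\sup\,(t/T)^{-\delta}\varrho^m|w(t,x)|.$$
By \eqref{heat2} the operator $\C H\C V$ is bounded on $X_T$.

\begin{lemma}\label{lem:right}
For all $\delta>0$ outside a countable set, $I-\C H\C V$ has a linear right inverse $\C G$ on $X_T$, bounded independently of $T$.
\end{lemma}
\begin{proof}
The map $w\mapsto T^{-\mu/2}w(Tt,\sqrt Tx)$ is an isometry of $X_T$ onto $X_1$ that commutes with $\C H\C V$. So let $T=1$. Let $Y$ be the space of continuous functions with finite norm $\sup(1+|x|)^m|\phi|$. For $\phi\in Y$ solve $w_t=a\Delta w+\C Vw$, $w(1)=\phi$, and put $\C M\phi=2^{-\mu}w(4,2\,\cdot)$. Let $\C M_0$ be the same operator with $\C V=0$. Its powers are bounded by \eqref{heat1}. If $\|\phi\|_Y\le1$, Duhamel's formula shows that $(\C M-\C M_0)\phi$ and its gradient are bounded by $C(1+|x|)^{-m-2}$. Thus $\C M-\C M_0$ is compact, and the spectrum of the complexification of $\C M$ outside the closed unit disc is countable. Choose $\delta$ so that it misses the circle of radius $4^\delta$. Let $\Pi_-$ and $\Pi_+$ be the real spectral projections for the inside and the outside of this circle.

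Given $h\in X_1$, we look for $\C Gh=h+z$ with $z_t=a\Delta z+\C V(z+h)$. For $\phi_k=2^{-k\mu}z(4^k,2^k\,\cdot)$, $k\le0$, this equation becomes $\phi_{k+1}=\C M\phi_k+j_k$. Here $j_k$ depends linearly on $h$ and $\|j_k\|_Y\le C4^{k\delta}\|h\|_1$. A solution is
$$\phi_k=\sum_{l<k}\C M^{k-1-l}\Pi_-j_l-\sum_{k\le l<0}\C M^{k-1-l}\Pi_+j_l,$$
where the negative powers are taken on the range of $\Pi_+$. It satisfies $\|\phi_k\|_Y\le C4^{k\delta}\|h\|_1$. Solving on each interval $[4^k,4^{k+1}]$ we get $z$ with $\|z\|_1\le C\|h\|_1$. In Duhamel's formula from the time $4^k$ the initial term tends to zero as $k\to-\infty$, by \eqref{heat1}. Hence $z=\C H\C V(z+h)$, as required.
\end{proof}

\begin{lemma}\label{lem:local}
Let $S$ be an expander with trace $A|x|^\mu$ that has $N\ge0$ unstable modes with distinct exponents. Let $|u_0-A|x|^\mu|\le C|x|^{-m+\eta}$ in $\Omega$ for some $\eta>0$. Then there is a weak solution with $u(0)=u_0$ and
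\begin{equation}\label{close}
t^{m/2}\|u(t)-S(t)\|_{L^\infty(\Omega)}\to0\quad\mbox{as }t\to0,
\end{equation}
and $G(T,u_0)$ contains an $N$-cube for all small $T>0$.
\end{lemma}
\begin{proof}
We may assume that $\eta\le\min\{m,1,2-d/q\}$ and $T\le1$. Fix $\delta\in(0,\eta/2)$ as in Lemma \ref{lem:right}.

\noindent\textbf{Step 1.} Put $\tilde u=\chi S+e^{ta\Delta_\Omega}(u_0-\chi A|x|^\mu)$. By \eqref{heat1}, $|\tilde u-S|\le C\varrho^{-m+\eta}$ in $\Omega$. The function $u=\tilde u+w$ solves \eqref{cgl} if $(I-\C H\C V)w=\C R(w)$, where
$$\C R(w)=\C H_\Omega\big(f(\tilde u+w)-\chi f(S)+R(\tilde u+w)+a[\Delta,\chi]S+g\big)-\C H\C Vw.$$
For $w=0$ the terms in the bracket other than $g$ add up to $O(\varrho^{-m-2+\eta})$, while $|\C H_\Omega g|\le Ct^{1-d/2q}$. Thus $\|\C R(0)\|_T\le CT^{\eta/2}$.

\noindent\textbf{Step 2.} We show that $\C R$ has an arbitrarily small Lipschitz constant on the ball $\|w\|_T\le\rho$ if first $\rho$ and then $T$ are chosen small. The function $f'$ is continuous and $f'(z)=\varrho^{-2}f'(\varrho^mz)$. So for each $\e>0$ there are $\rho$ and $C_\e$ such that
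$$|f'(\tilde u+w)-\C V|\le\e\varrho^{-2}+C_\e\quad\mbox{in }\Omega,\ \mbox{ whenever }\|w\|_T\le\rho.$$
Next, with $\phi=\C H\C Vw$ we have
$$(\C H_\Omega-\C H)\C Vw=(\chi-1)\phi+\C H_\Omega\big((1-\chi)\C Vw+a[\Delta,\chi]\phi\big),$$
and by \eqref{heat2} this has norm at most $CT\|w\|_T$. Using \eqref{heat2} again, the Lipschitz constant is at most $\Lambda=C\e+C(1+C_\e)T$.

\noindent\textbf{Step 3.} Let $\psi_j$ be the modes and $\sigma_j\ge1>\delta$ their exponents. For $c\in\br^N$ put $\psi^c=\sum c_jT^{-\sigma_j}\psi_j$. Then $\psi^c\in X_T$, and $\psi^c=\C H\C V\psi^c$ by Duhamel's formula. The profiles of the modes are eigenfunctions of one linear operator for distinct eigenvalues, so they are independent. By scaling, there is $C_1$ independent of $T$ with
$$C_1^{-1}|c|\le\sup_x\varrho^m|\psi^c(T,x)|\le\|\psi^c\|_T\le C_1|c|.$$
For small $\Lambda$, $T$ and $|c|$, the contraction principle gives a solution $w^c$ of $w=\psi^c+\C G\C R(w)$ in the ball of radius $\rho$, and
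$$\|w^c-w^{c'}-\psi^{c-c'}\|_T\le2C_1\|\C G\|\Lambda\,|c-c'|.$$
If $\Lambda$ is small, $c\mapsto w^c(T)$ is therefore injective. The function $w^c$ lies in the range of $\C H_\Omega$ and vanishes outside $\Omega$. Hence $c\mapsto u^c(T)=\tilde u(T)+w^c(T)$ is a continuous injection of a ball of $\br^N$ into $H$.

\noindent\textbf{Step 4.} Each $u^c$ is bounded on $[\tau,T]\times\Omega$ for $\tau>0$, so it is a weak solution there. We have $|u^c|\le C|x|^{-m}\in H$, and $u^c(\tau)\to u_0$ in $H$ by dominated convergence. Letting $\tau\to0$ in \eqref{energy} we see that $u^c$ is a weak solution on $[0,T]$. We continue it by any weak solution. Finally \eqref{close} follows from $|u^c-S|\le C\varrho^{-m+\eta}+\rho(t/T)^\delta\varrho^{-m}$.
\end{proof}

\subsection{Expanders with many unstable modes}

Let $L=m(d-2-m)$. From now on, except in Section \ref{sec:nonunique}, we make two assumptions.
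\begin{itemize}
\item[$H(p)$:] $d\ge3$, $b>0$ and $(p-1)L>b^2/4$.
\item[$H(\alpha,\beta)$:] $\alpha\ge\alpha_0$ and $\beta\le-\alpha_0$, where $\alpha_0=\alpha_0(d,p)$ is sufficiently large.
\end{itemize}
The first one means that $\frac{d+2}{d-2}<p<p_{JL}$, where $p_{JL}=\infty$ for $d\le10$ and $p_{JL}=1+4/(d-4-2\sqrt{d-1})$ for $d\ge11$. Complex conjugation reverses the signs in the second one.

The angle $\theta=\pi+\arctan\beta-\arctan\alpha$ is small when $\alpha_0$ is large. Since $-Q=L+\omega^2-i\omega b$, there is a unique small $\omega$ with $\arg(-Q)=\theta$. We fix this $\omega$. Then $aQ=(1+i\beta)A_*^{p-1}$ for some $A_*>0$, and
$$U(x)=A_*|x|^{-m+i\omega}$$
solves $a\Delta U+f(U)=0$ for $x\ne0$. Note that $(a/|a|,\omega)\to(i,0)$ as $\alpha_0\to\infty$.

For radial $v$ we have $a\Delta(Uv)+f(Uv)=aUr^{-2}\C N(v)$, where
$$\C N(v)=D^2v+(b+2i\omega)Dv+Q(1-|v|^{p-1})v.$$
The equations for a profile $\Phi=Uv$ and for a mode $\Psi=Uw$ are
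\begin{align}
&\C N(v)+\frac{r^2}{2a}Dv=0,\label{eqv}\\
&\C N'(v)w+\frac{r^2}{2a}(D-2\sigma)w=0.\label{eqw}
\end{align}
We call $v$ regular if $Uv$ extends to a radial $C^2$ function near the origin, and likewise $w$. Regular solutions are determined by the value of this extension at the origin. They depend continuously on that value and on the coefficients.

We regard linear equations as real systems for $w=(w_1,w_2)$. Multiplication by $a$ is then a real matrix $\mathsf a$ with determinant $|a|^2$. We also use solutions of these systems with values in $\bc^2$, and write $\Re$ for the componentwise real part. In this notation $\C N'(1)=P(D)$ with
$$P(z)=\begin{pmatrix}z^2+bz+(p-1)(L+\omega^2)&-2\omega z\\ 2\omega z-(p-1)\omega b&z^2+bz\end{pmatrix}.$$
For $\omega=0$ the roots of $\det P$ are $0$, $-b$, and a nonreal pair with real part $-b/2$. So for small $\omega$ they are
$$0,\qquad\lambda=-\nu+i\kappa,\qquad\bar\lambda,\qquad\lambda_3,\qquad\mbox{with }\ \kappa>0,\quad\lambda_3<-\nu<0.$$
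The kernel of $P(0)$ is spanned by $e_0=(0,1)$. That of $P(\lambda)$ is spanned by a vector $e_\lambda$ with first component $1$, equal to $(1,0)$ when $\omega=0$.

Consider first \eqref{eqw} with $v\equiv1$ and $\sigma\ge0$. For $\tau\in\{0,\lambda\}$ it has the solution
\begin{equation}\label{series}
\varphi_\tau^\sigma(r)=\sum_{k\ge0}c_kr^{\tau+2k},\qquad c_0=e_\tau,\quad\mathsf aP(\tau+2k)c_k=\Big(\sigma-\frac\tau2-k+1\Big)c_{k-1}.
\end{equation}
The series converges for all $r>0$, because $P(\tau+2k)$ is invertible for $k\ge1$ with inverse $O(k^{-2})$. If $w$ is any solution, then $\hat w=r^{-2\sigma}w$ satisfies
\begin{equation}\label{hat}
D^2\hat w+\Big(b+2i\omega+4\sigma+\frac{r^2}{2a}\Big)D\hat w=-P(2\sigma)\hat w.
\end{equation}
By Lemma \ref{lem:far} the limit $\Theta_\sigma w=\hat w(\infty)$ exists. We define
$$K(\sigma)=\det(\Theta_\sigma\varphi_0^\sigma,\Theta_\sigma\varphi_\lambda^\sigma)\in\bc.$$
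Since $\varphi_0^0\equiv e_0$, we have $K(0)=-\ell$, where $\ell$ is the first component of $\varphi_\lambda^0(\infty)$.

\begin{lemma}\label{lem:outer}
We have $\ell\ne0$. For every $\zeta\in\bc\setminus\{0\}$ the sequence $\re(\zeta K(j))$, $j=1,2,\dots$, has infinitely many positive and infinitely many negative terms.
\end{lemma}
\begin{proof}
A dilation of $r$ replaces $a$ by $a/|a|$ and multiplies $\ell$ by a nonzero number. By Lemma \ref{lem:far}(i), $\ell$ is continuous in $(a,\omega)$ for $|a|=1$, $\re a\ge0$ and small $\omega$. So for the first claim it suffices to consider $a=i$, $\omega=0$. The system for $\varphi^0_\lambda=(w_1,w_2)$ is then
$$(D-\lambda)(D-\bar\lambda)w_1+\frac{r^2}2Dw_2=0,\qquad(D+b)Dw_2=\frac{r^2}2Dw_1.$$
Hence $w_1=\sum\gamma_kr^{\lambda+4k}$, with $\gamma_0=1$ and
$$\frac{\gamma_{k+1}}{\gamma_k}=-\frac{k+a_1}{64(k+1)(k+b_1)(k+b_2)},\qquad a_1=\frac\lambda4,\quad b_1=1+\frac{i\kappa}2,\quad b_2=\frac{\lambda+b+2}4.$$
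That is, $w_1=r^\lambda\,{}_1F_2(a_1;b_1,b_2;-r^4/64)$. We use the classical expansion \cite[Section 16.11]{NIST}, valid as $x\to+\infty$:
$${}_1F_2(a_1;b_1,b_2;-x)=\Big(\frac{\Gamma(b_1)\Gamma(b_2)}{\Gamma(b_1-a_1)\Gamma(b_2-a_1)}+O(x^{-1})\Big)x^{-a_1}+O\big(x^{\frac14+\frac12\re(a_1-b_1-b_2)}\big).$$
The last exponent equals $-\frac12-\frac b8$, while $\re a_1=-\frac b8$. Thus $\ell$ is $64^{a_1}$ times the quotient of Gamma functions. All four arguments have positive real part, so $\ell\ne0$.

We return to the actual $a$ and $\omega$, and let $\sigma\ge1$. Comparison of the coefficients in \eqref{series} gives
$$(\sigma-\tfrac12D)\varphi_\tau^\sigma=(\sigma-\tfrac\tau2)\varphi_\tau^{\sigma-1}.$$
For any solution $w$, Lemma \ref{lem:far}(ii) applied to \eqref{hat} gives
$$r^{2-2\sigma}(\sigma-\tfrac12D)w=-\tfrac12r^2D\hat w\to\mathsf aP(2\sigma)\Theta_\sigma w.$$
We combine these identities for $\tau=0,\lambda$ and take determinants:
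\begin{equation}\label{recurrence}
|a|^2\det P(2\sigma)\,K(\sigma)=\sigma\Big(\sigma-\frac\lambda2\Big)K(\sigma-1).
\end{equation}
Here $\det P(2\sigma)>0$. So $K(j)\neq0$ for all $j$, and the argument of $K$ decreases by $\arctan\frac\kappa{2j+\nu}$ from $j-1$ to $j$. These angles tend to zero and have infinite sum, which proves the second claim.
\end{proof}

Next we study regular solutions. Where $v\ne0$, put $Z=Dv/v$ and $\Xi=(\log|v|,Z)\in\br^3$. Equation \eqref{eqv} becomes
$$D\log|v|=\re Z,\qquad DZ=-Z^2-\Big(b+2i\omega+\frac{r^2}{2a}\Big)Z+Q(|v|^{p-1}-1).$$
We write this as
\begin{equation}\label{Xi}
D\Xi=(J+r^2B)\Xi+O(|\Xi|^2).
\end{equation}
Its linear part is \eqref{eqw} with $v\equiv1$ and $\sigma=0$, written for $(w_1,Dw)$. The eigenvalues of $J$ are $\lambda,\bar\lambda,\lambda_3$. The equation $\C N(v)=0$ corresponds to $B=0$. Variation of constants and Gronwall's lemma give $\delta_0>0$ such that
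\begin{equation}\label{stable}
|\Xi(r_1)|\le\delta_0\quad\Longrightarrow\quad|\Xi(r)|\le C(r_1/r)^\nu|\Xi(r_1)|\quad\mbox{for }r_1\le r\le1.
\end{equation}
If $B=0$, this holds for all $r\ge r_1>0$, uniformly for small $\omega$.

\begin{lemma}\label{lem:inner}
There are a regular solution $v_0$ of $\C N(v_0)=0$ and $c_*\in\bc\setminus\{0\}$ such that, as $r\to\infty$,
\begin{equation}\label{inner}
D^j(v_0-1)=\Re(c_*\lambda^jr^\lambda e_\lambda)+o(r^{-\nu}),\qquad j=0,1,2.
\end{equation}
\end{lemma}
\begin{proof}
Take the regular solution with $r^\mu v_0\to1$ at the origin. If $\omega=0$, it is real and
$$D\Big(\frac12(Dv_0)^2-\frac L2v_0^2+\frac L{p+1}|v_0|^{p+1}\Big)=-b(Dv_0)^2.$$
The bracket starts from zero and so is negative. Hence $v_0$ stays positive and bounded, and $(v_0,Dv_0)\to(1,0)$ by LaSalle's principle. By continuous dependence there is $r_1$ such that the corresponding $\Xi_0$ satisfies $|\Xi_0(r_1)|<\delta_0$ for all small $\omega$. Then $\Xi_0=O(r^{-\nu})$ by \eqref{stable}, and variation of constants gives
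$$\Xi_0=\Re\big(c_*r^\lambda(1,\lambda e_\lambda)\big)+o(r^{-\nu}).$$
The number $c_*$ is given by a uniformly convergent integral, so it is continuous in $\omega$.

For $\omega=0$ the orbit lies in the plane $\im Z=0$, on which $J$ has only the eigenvalues $\lambda,\bar\lambda$. If $c_*$ vanished, we would get
$$r^\nu|\Xi_0(r)|\le C\int_r^\infty s^\nu|\Xi_0|^2\,\frac{ds}s\le Cr^{-\nu}\sup_{s\ge r}s^\nu|\Xi_0(s)|.$$
This forces $v_0\equiv1$, which is false. So $c_*\ne0$ for small $\omega$. Since $Z=O(r^{-\nu})$, the limit $v_0(\infty)$ exists and has modulus one. We divide $v_0$ by it. Integration of $Z$ gives \eqref{inner} for $j=0,1$, and the equation gives it for $j=2$.
\end{proof}

The following elementary lemma carries such an expansion from the scale $\e$ to the scale $1$.

\begin{lemma}\label{lem:match}
Let $J,B$ be real matrices with $\|e^{sJ}\|\le Ce^{-\nu s}$ for $s\ge0$. Let $y_\e$ be real solutions of
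$$Dy_\e=(J+r^2B+E_\e(r))y_\e\quad\mbox{on }[\e r_1,1],\qquad\|E_\e(r)\|\le C(\e/r)^\nu.$$
Assume that $y_\e(\e r)\to y_0(r)$ for each $r\ge r_1$ as $\e\to0$, where $y_0(r)=\Re(r^\lambda\xi)+o(r^{-\nu})$ as $r\to\infty$. Let $Y$ solve $DY=(J+r^2B)Y$ with $r^{-\lambda}Y\to\xi$ as $r\to0$. Then
$$y_\e(1)=\Re(\e^{-\lambda}Y(1))+o(\e^\nu).$$
\end{lemma}
\begin{proof}
The function $z_\e=(r/\e)^\nu(y_\e-\Re(\e^{-\lambda}Y))$ satisfies
$$Dz_\e=(J+\nu+r^2B+E_\e)z_\e+O((\e/r)^\nu).$$
The integral of $r^2+\|E_\e\|$ against $dr/r$ is bounded. So Gronwall's lemma gives $|z_\e(1)|\le C(|z_\e(\e r_2)|+r_2^{-\nu})$ for every fixed $r_2\ge r_1$, with $C$ independent of $r_2$. Let $\e\to0$ and then $r_2\to\infty$.
\end{proof}

\begin{lemma}\label{lem:modes}
For every $N$ there is an expander with trace $U$ that has $N$ unstable modes with distinct exponents.
\end{lemma}
\begin{proof}
\noindent\textbf{Step 1.} Profiles with a small core. Let $v_\e$ be the regular solution of \eqref{eqv} with $(Uv_\e)(0)=\e^\mu(Uv_0)(0)$. The function $v_\e(\e\,\cdot)$ solves \eqref{eqv} with $\e^2r^2$ in place of $r^2$, so it tends to $v_0$ in $C^1_{loc}(0,\infty)$. By \eqref{stable}, $|\Xi_\e(r)|\le C(\e/r)^\nu$ on $[\e r_1,1]$. The phase of $v_\e$ therefore changes by $O(r_2^{-\nu})$ on $[\e r_2,1]$ for each $r_2\ge r_1$, and $v_\e(1)\to1$. We multiply $v_\e$ by a constant of modulus one so that $v_\e(1)>0$. Then still $v_\e(\e\,\cdot)\to v_0$, and
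\begin{equation}\label{near1}
|v_\e(r)-1|\le C(\e/r)^\nu\quad\mbox{on }[\e r_1,1].
\end{equation}

\noindent\textbf{Step 2.} The trace. Apply Lemma \ref{lem:match} to \eqref{Xi}, writing the quadratic term as $E_\e\Xi_\e$. It shows that the Cauchy data of $v_\e-1$ at $r=1$ agree up to $o(\e^\nu)$ with those of
$$\Re(c_*\e^{-\lambda}\varphi_\lambda^0)+s_\e e_0,$$
for a suitable real $s_\e=O(\e^\nu)$. This function solves the linearization of \eqref{eqv} at $1$. So it agrees with $v_\e-1$ up to $o(\e^\nu)$ in $C^1[1,r_0]$ for each fixed $r_0$. By Lemma \ref{lem:far}(i), applied to $v_\e-1$ and to the linear solution, both change by $O(\e^\nu/r_0)$ on $[r_0,\infty)$. Hence $v_\e\to1$ uniformly on $[1,\infty)$, and
$$|v_\e(\infty)|=1+\e^\nu\re(c_*\ell\,\e^{-i\kappa})+o(\e^\nu).$$
The left side is continuous in $\e$, and $c_*\ell\ne0$. So there is a sequence $\e_n\to0$ with $|v_{\e_n}(\infty)|=1$. We may assume that $\e_n^{-i\kappa}\to\zeta$, where $|\zeta|=1$.

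\noindent\textbf{Step 3.} A determinant for the modes. For $\sigma\ge0$ let $w^1,w^2$ be the regular solutions of \eqref{eqw} with $v=v_\e$ for which $w^1/v_\e\to i$ and $w^2/v_\e\to-\mu$ at the origin. They are linearly independent. As $\e\to0$ we have $w^1(\e\,\cdot)\to iv_0$ and $w^2(\e\,\cdot)\to Dv_0$ in $C^1_{loc}(0,\infty)$, because these limits are the regular solutions of $\C N'(v_0)w=0$ with the same data. The functions $r^{-2\sigma}w^j$ satisfy \eqref{hat} with an additional coefficient of size $O(|v_\e-1|)$ on the right. By Lemma \ref{lem:far}, the real number
$$K_\e(\sigma)=\lim_{r\to\infty}\det(r^{-2\sigma}w^1,r^{-2\sigma}w^2)$$
exists and is continuous in $\sigma$.

Fix $\sigma$ and consider $y_\e=(w^1,Dw^1)\wedge(w^2,Dw^2)\in\Lambda^2\br^4$. By \eqref{near1} it solves a system of the form in Lemma \ref{lem:match}. The constant matrix of this system is diagonalizable, and its eigenvalues are the sums of two distinct roots of $\det P$. All of them have real part at most $-\nu$. By \eqref{inner},
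$$y_0=(iv_0,iDv_0)\wedge(Dv_0,D^2v_0)=\Re\big(c_*\lambda r^\lambda(e_0,0)\wedge(e_\lambda,\lambda e_\lambda)\big)+o(r^{-\nu}).$$
So Lemma \ref{lem:match} applies with $Y=c_*\lambda\,(\varphi_0^\sigma,D\varphi_0^\sigma)\wedge(\varphi_\lambda^\sigma,D\varphi_\lambda^\sigma)$. By Lemma \ref{lem:far}(i), the linear map that sends Cauchy data at $r=1$ to $\lim r^{-2\sigma}w$ converges, as $\e\to0$, to the same map for $v\equiv1$. Applying its second exterior power to $y_\e(1)$, we obtain
$$\e_n^{-\nu}K_{\e_n}(\sigma)\to\re(c_*\lambda\zeta K(\sigma)).$$

\noindent\textbf{Step 4.} By Lemma \ref{lem:outer} this limit has alternating strict signs at some integers $1\le j_0<\dots<j_N$. So for large $n$ the function $K_{\e_n}$ has at least $N$ zeros in $(1,\infty)$. At each of them a nontrivial real combination $w$ of $w^1,w^2$ satisfies $r^{-2\sigma}w\to0$. By Lemma \ref{lem:far}(ii) it decays faster than every power. Thus $Uw$ is the profile of an unstable mode of the expander with profile $Uv_{\e_n}$. Dividing the expander and its modes by $v_{\e_n}(\infty)$, we make the trace equal to $U$.
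\end{proof}

\subsection{A criterion for infinite dimension}

\begin{theorem}\label{thm:criterion}
Assume $H(p)$ and $H(\alpha,\beta)$. Suppose that \eqref{cgl} has a relative equilibrium $W$ such that
$$|W(x)-e^{i\gamma}U(x-x_0)|\le C|x-x_0|^{-m+\eta}\quad\mbox{in }\Omega$$
for some $x_0\in\Omega$, $\gamma\in\br$ and $\eta>0$. Then for every $t>0$ the subset $G(t,W)$ of the global attractor contains an $N$-cube for every $N$.
\end{theorem}
\begin{proof}
Move $x_0$ to the origin and multiply the expander of Lemma \ref{lem:modes} by $e^{i\gamma}$. By Lemma \ref{lem:local} the set $G(T,W)$ contains an $N$-cube for some $T\le t$. Lemma \ref{lem:inside} completes the proof.
\end{proof}

\begin{remark}
In this situation the topological, Hausdorff and fractal dimensions of $\C A$ are infinite, and no continuous map of $\C A$ into a finite dimensional space is injective. Every closed set that attracts bounded sets contains $\C A$. So there is no inertial manifold and no exponential attractor.
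\end{remark}

\section{Applications}\label{sec:app}

To apply Theorem \ref{thm:criterion} we need a relative equilibrium with one singular point. Since $b>0$, the function $U$ belongs to $H^1_{loc}\cap L^{p+1}_{loc}$. Since $d\ge3$, the space $C_c^\infty(\Omega\setminus\{x_0\})$ is dense in $V$. Hence a function from $V$ that solves a stationary equation away from $x_0$ solves it weakly in $\Omega$.

\subsection{Attractor for the unforced equation in a ball}

\noindent\textbf{Problem ($\C P_1$).} Equation \eqref{cgl} in the unit ball of $\br^d$ with $g=0$.

\smallskip
We obtain the relative equilibrium by perturbing the singular solution of a real elliptic equation studied by Merle and Peletier \cite{MP}.

\begin{lemma}\label{lem:ball}
For every small $\omega$ there are $z\in\bc$ and a solution of
\begin{equation}\label{rot}
\C N(v)+zr^2v=0\quad\mbox{on }(0,1]
\end{equation}
with $v(1)=0$ and $|v-1|+|Dv|\le Cr^2$.
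\end{lemma}
\begin{proof}
For $y=(v-1,Dv)$ equation \eqref{rot} has the form $Dy=J_4y+n(r,y)$, where $n$ is smooth near $y=0$ and $n=O(r^2+|y|^2)$. The eigenvalues of $J_4$ are the roots of $\det P$, so $e^{sJ_4}$ is bounded for $s\ge0$. For bounded $z$ and small $r_0$ the equation
$$y(r)=\int_0^r(r/s)^{J_4}n(s,y(s))\,\frac{ds}s$$
is solved by contraction in the norm $\sup_{r\le r_0}r^{-2}|y|$. The solution $v(r;z,\omega)$ is of class $C^1$ in $(z,\omega)$, and we continue it in $r$.

For $\omega=0$ the function $Y=r^{-m}v$ solves $\Delta Y+zY+L|Y|^{p-1}Y=0$. If $z=1$, it is real. It is global, because $\frac12Y'^2+\frac12Y^2+\frac L{p+1}|Y|^{p+1}$ does not increase. By Sturm comparison with $\Delta Y+Y=0$ it has a zero $r_1$. For $z>0$ we have $v(r;z,0)=v(\sqrt z\,r;1,0)$. So $v(1;z_0,0)=0$ for $z_0=r_1^2$, and the derivative of $v(1;z,0)$ with respect to $\re z$ at $z_0$ is real and nonzero.

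The derivative of $Y$ with respect to $\im z$ at $z_0$ is $ih$, where $h$ is real, $|h|+|Dh|=O(r^{2-m})$, and
$$\Delta h+(z_0+L|Y|^{p-1})h=-Y.$$
Green's formula gives $h(1)Y'(1)=\int_0^1Y^2r^{d-1}dr\ne0$. So $z\mapsto v(1;z,0)$ has an invertible derivative at $z_0$, and the implicit function theorem applies.
\end{proof}

\begin{theorem}\label{thm:ball}
Assume $H(p)$ and $H(\alpha,\beta)$. There is $R>0$ such that the global attractor of Problem ($\C P_1$) contains an $N$-cube for every $N$.
\end{theorem}
\begin{proof}
Let $W=Uv$ with $v$ from Lemma \ref{lem:ball}. Then $W\in V$ and $a\Delta W+azW+f(W)=0$. Write $az=R-ic$ with $R,c\in\br$. The function $e^{ict}W$ solves Problem ($\C P_1$), and \eqref{energy} shows that $R>0$. Since $|W-U|\le C|x|^{-m+2}$, Theorem \ref{thm:criterion} applies.
\end{proof}

\subsection{Attractor for the forced equation in a three dimensional domain}

\noindent\textbf{Problem ($\C P_2$).} Equation \eqref{cgl} in an arbitrary smooth bounded domain $\Omega\subset\br^3$, with $p>5$, $R\in\br$ and $g\in L^2(\Omega)$.

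\smallskip
Here $H(p)$ holds, $0<m<\frac12$ and $pL=2-m-m^2$. We shall see that a singularity with prescribed position and phase imposes two real conditions on the force. In three dimensions the position and the phase supply four parameters with which to meet them. The position of a singular point was used as a parameter for scalar elliptic equations by R\'eba\"\i\ \cite{Rebai}.

Put $\C E(u)=a\Delta u+Ru+f(u)$ and $\C W=\chi U+C_c^\infty(\Omega\setminus\{0\})$. Each $W\in\C W$ is an equilibrium for the force $g_W=-\C E(W)$. This force equals $-RU$ near the origin and belongs to $H^1(\Omega)$. Let $\tau=m/2$. Let $E$ and $F$ be the spaces of complex functions with finite norms
$$\|w\|_E=\sum_{j=0}^2\big\||x|^{j-\tau-3/2}\nabla^jw\big\|_H,\qquad\|h\|_F=\big\||x|^{1/2-\tau}h\big\|_H,$$
where the elements of $E$ vanish on $\partial\Omega$. Then $H\subset F$ and $E\subset V$. Sobolev's inequality on dyadic annuli gives $|w(x)|\le C|x|^\tau\|w\|_E$. We enlarge $E$ to
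$$\hat E=E\oplus\mathrm{span}_\br\{i\chi U,\ \chi\partial_1U,\ \chi\partial_2U,\ \chi\partial_3U\}.$$
The operator $\C L_W=a\Delta+R+f'(W)$, applied in $\Omega\setminus\{0\}$, is bounded from $\hat E$ to $F$. Indeed, $a\Delta+f'(U)$ annihilates $iU$ and $\partial_jU$, and these functions lie in $H$.

\begin{lemma}\label{lem:index}
For every $W\in\C W$ the operator $\C L_W:\hat E\to F$ is Fredholm of real index $2$.
\end{lemma}
\begin{proof}
Multiplication by a bounded function is compact from $E$ to $F$. Multiplication by $|x|^{i\omega}$ is an automorphism of both spaces. So on $E$ it suffices to consider
$$\C L^\omega w=|x|^{-i\omega}\Delta(|x|^{i\omega}w)-\chi Q|x|^{-2}\big(w+(p-1)\re w\big).$$
This operator is norm continuous in $\omega$. Kondrat'ev's theorem \cite[Chapter 6]{KMR} says that such an elliptic system, homogeneous near the origin, is Fredholm from $E$ to $F$ if no indicial root has real part $\tau$. The indicial roots are the solutions $\gamma$ of
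$$\det\big(P(\gamma+m)-l(l+1)I\big)=0,\qquad l=0,1,\dots$$

For $\omega=0$ the operator is the direct sum of the real scalar operators $\Delta+c\chi|x|^{-2}$ with $c=pL$ and $c=L$. Their roots satisfy $\gamma(\gamma+1)=l(l+1)-c$. Let $c$ vary in $[0,pL]$. If $l=0$, then $\re\gamma\le0$. If $l\ge1$, then $\gamma(\gamma+1)\ge m(m+1)$, so $\gamma\ge m$ or $\gamma\le-1-m$. No root meets the line $\re\gamma=\tau$, and both scalar operators have the index of $\Delta$. For $0<\tau<1$ this index is $-1$: the Laplacian is injective, and its range consists of those $h$ for which $\Delta_\Omega^{-1}h$ vanishes at the origin. Thus $\C L^0$ has index $-2$.

For $\gamma=\tau+ik$ the matrix above equals $-(k^2+l(l+1))I+O(1+|k|)$. So the line remains free of roots for small $\omega$, with a bound on $\omega$ that depends only on $p$. The index on $E$ is therefore $-2$, and on $\hat E$ it is $2$.
\end{proof}

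\begin{lemma}\label{lem:onto}
The forces $g_W$ with $W\in\C W$ and $\C L_W\hat E=F$ form a dense subset of $V^*$.
\end{lemma}
\begin{proof}
The map $\C E:V\to V^*$ is continuous. It is onto by the Galerkin method, since
$$-\re\langle\C E(u),u\rangle=\|\nabla u\|_H^2-R\|u\|_H^2+\|u\|_{L^{p+1}}^{p+1}$$
is coercive. The set $\C W$ is dense in $V$. So for a nonempty open $\C U\subset V^*$ there are $W\in\C W$ with $g_W\in\C U$. Among them choose one for which the codimension of the range of $\C L_W$ is least. We claim that this codimension is zero.

Otherwise some nonzero $\psi\in F^*$ annihilates the range. By Lemma \ref{lem:index} there is also a nonzero $w\in\ker\C L_W$. In the connected set $\Omega\setminus\{0\}$ both functions belong to $H^2_{loc}$ and locally satisfy an inequality $|\Delta\phi|\le C|\phi|$. They are continuous, and by unique continuation neither vanishes on an open set. Choose $x_1\ne0$ with $w(x_1)\ne0$ and $\psi(x_1)\ne0$.

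For $\phi\in C_c^\infty(\br^3)$ put $W_\e=W+\phi((x-x_1)/\e)$. As $\e\to0$, we have $W_\e\to W$ in $V$ and $\|\C L_{W_\e}-\C L_W\|=O(\e^{3/2})$. The codimension of the range cannot increase under a small perturbation, and it cannot decrease by the choice of $W$. So the kernels have equal dimension, and there are $w_\e\in\ker\C L_{W_\e}$ with $w_\e\to w$ in $\hat E$. With the dot denoting the scalar product in $\br^2$, we get
$$0=\int_\Omega\psi\cdot\C L_{W_\e}w_\e\,dx=\int_\Omega\psi\cdot\big(f'(W_\e)-f'(W)\big)w_\e\,dx.$$
Divide by $\e^3$ and let $\e\to0$. Since $w_\e\to w$ uniformly near $x_1$,
$$\int_{\br^3}\psi(x_1)\cdot\big(f'(W(x_1)+\phi(y))-f'(W(x_1))\big)w(x_1)\,dy=0.$$
Let $\phi$ approximate a constant multiple of the indicator function of a ball. It follows that $\psi(x_1)\cdot f'(z)w(x_1)$ does not depend on $z\in\bc$. It is therefore zero, as $f'(0)=0$. But for $|z|=1$ and $\xi=w(x_1)$ we have $f'(z)\xi=-(1+i\beta)(\xi+(p-1)(z\cdot\xi)z)$, and these vectors span $\br^2$. Hence $\psi(x_1)=0$, a contradiction.
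\end{proof}

\begin{lemma}\label{lem:persist}
Let $W\in\C W$ and $\C L_W\hat E=F$. For every $g$ close enough to $g_W$ in $H$, Problem ($\C P_2$) has an equilibrium $u$ such that $u-e^{i\gamma}U(\cdot-\xi)$ is bounded for some $\gamma\in\br$ and $\xi\in\Omega$.
\end{lemma}
\begin{proof}
For small $\xi\in\br^3$ the map $T_\xi(x)=x+\chi(x)\xi$ is a diffeomorphism of $\Omega$. The pulled back Laplacian $\Delta_\xi$ depends smoothly on $\xi$ and equals $\Delta$ near the origin. For $w\in E$ put $u=e^{i\gamma}(W+w)\circ T_\xi^{-1}$ and
\begin{align*}
\C F(w,\gamma,\xi)&=e^{-i\gamma}(\C E(u)+g_W)\circ T_\xi\\
&=a(\Delta_\xi-\Delta)W+a\Delta_\xi w+Rw+f(W+w)-f(W)+e^{-i\gamma}g_W\circ T_\xi-g_W.
\end{align*}
This is a $C^1$ map from a neighborhood of zero in $E\times\br^4$ to $F$. For the terms with $f$ this follows from $|w|\le C\|w\|_E$ and the homogeneity of $f'$. For the last two terms it follows from $g_W\in H^1$. We have $\C F(0)=0$ and
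$$\C F'(0)(w,\gamma,\xi)=\C L_W(w+i\gamma W-\chi\,\xi\cdot\nabla W).$$
This derivative is onto, so $\C F$ has a continuous local right inverse $\Sigma$ with $\Sigma(0)=0$. The function $u$ is an equilibrium for the force $g$ if
$$(w,\gamma,\xi)=\Sigma\big(e^{-i\gamma}(g_W-g)\circ T_\xi\big).$$
The right side does not involve $w$. If $\|g-g_W\|_H$ is small, its last four components define a continuous map of a small closed ball of $\br^4$ into itself. Brouwer's theorem gives $(\gamma,\xi)$, and the first component gives $w$.
\end{proof}

Lemmata \ref{lem:onto} and \ref{lem:persist} verify the assumption of Theorem \ref{thm:criterion} with $\eta=m$. Taking the union of the neighborhoods from Lemma \ref{lem:persist}, we arrive at our main result.

\begin{theorem}\label{thm:open}
Let $p>5$ and assume $H(\alpha,\beta)$. For every smooth bounded domain $\Omega\subset\br^3$ and every $R\in\br$ there is a set $\C O$, open in $L^2(\Omega)$ and dense in $V^*$, with the following property. For each $g\in\C O$ Problem ($\C P_2$) has an equilibrium $W$ such that $G(t,W)$ contains an $N$-cube for all $t>0$ and all $N$. In particular the global attractor has infinite topological dimension.
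\end{theorem}

\begin{remark}
Being open, $\C O$ contains polynomials and functions from $C_c^\infty(\Omega)$. For $p=7$, equation \eqref{cgl} is a system of two real reaction-diffusion equations with a polynomial nonlinearity.
\end{remark}

\subsection{The threshold for uniqueness of weak solutions}\label{sec:nonunique}

We now drop $H(p)$ and $H(\alpha,\beta)$, and allow any $d\ge1$. The case $N=0$ of Lemma \ref{lem:local} determines the powers for which the semiflow can be multivalued.

\begin{lemma}\label{lem:two}
Let $p>1+4/d$ and $\alpha\in\br$. If $|\beta|$ is sufficiently large, there are two different expanders with the same trace.
\end{lemma}
\begin{proof}
Let $\mu_0=-m(1+i\beta)$ and $\mu=\mu_0+i\omega'$ with $|\omega'|\le1$. Define $k>0$ by $k^{p-1}=m/2$. Equation \eqref{profile} reads
\begin{equation}\label{flat}
a\Delta\Phi+\frac r2\Phi'-\frac{i\omega'}2\Phi+(1+i\beta)(k^{p-1}-|\Phi|^{p-1})\Phi=0,\qquad\Phi'(0)=0.
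\end{equation}
Put $s_0=d-2m>0$. Multiplying by $\bar\Phi$ and taking the real part, we get
$$I(r):=r^{d-1}\Big(\re(a\bar\Phi\Phi')+\frac r4|\Phi|^2\Big)=\int_0^r\Big(|\Phi'|^2+|\Phi|^{p+1}+\frac{s_0}4|\Phi|^2\Big)s^{d-1}ds.$$

\noindent\textbf{Step 1.} If $|\beta|$ is large, no global solution has $|\Phi(1)|=k/2$. In this step the constants depend only on $\alpha,d,p$. The two expressions for $I$ give $I\le C(1+I')^\vartheta$ on $[2,3]$, with $\vartheta=\frac12+\frac1{p+1}<1$. Since $I(3)$ is finite, $I(2)\le C$, and so $\|\Phi\|_{H^1(1,2)}\le C$. If $|\Phi(1)|=k/2$, then $k/4\le|\Phi|\le3k/4$ on an interval $[1,1+1/C]$. Multiply \eqref{flat} by $\bar\Phi$ and by a nonnegative test function supported there, and integrate. This gives $|1+i\beta|\le C$. We fix any $\beta$ that violates this bound.

\noindent\textbf{Step 2.} For some $\omega'$ there is an expander with $|\Phi(1)|>k/2$. For small $\e>0$ take $\omega'=-4d\alpha(1+\beta^2)\e$ and $\Phi(0)=k(1-c\e)$, where $c=2d(1-\alpha\beta)$. The linearization of \eqref{flat} at $\Phi=k$, $\omega'=0$ is solved by a quadratic polynomial, and we find
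\begin{equation}\label{poly}
\Phi=k\big(1-\e((1+i\beta)r^2+c)\big)+o(\e)\quad\mbox{in }C^1[0,r_0]
\end{equation}
for each fixed $r_0$. Put $n=1-|\Phi/k|^{p-1}$, $Z=D\Phi/\Phi$ and $Y=Z-i\omega'-\mu_0n$. Then
$$Dn=(1-n)\big(2n-(p-1)\re Y\big),\qquad DZ+Z^2+(d-2)Z+\frac{r^2}{2a}Y=0.$$
In the region $|\omega'|<n<1$, $(p-1)|Y|<n$ we have $|Z|\le Cn$, and hence
$$Dn\ge n(1-n),\qquad\Big|DY+\frac{r^2}{2a}Y\Big|\le Cn.$$
Since $\re(1/a)>0$, a solution cannot leave this region for $r\ge r_0$ if $r_0$ is large, independently of $\e$. By \eqref{poly}, $n(r_0)=(p-1)\e(r_0^2+c)+o(\e)$ and $|Y(r_0)|\le C\e+o(\e)$, with $C$ independent of $r_0$. So the solution is in the region at $r_0$ if first $r_0$ is large and then $\e$ is small. It is then global, $1-n=O(r^{-1})$ and $Y=O(r^{-2})$. Thus $Z-\mu=Y-\mu_0(1-n)=O(r^{-1})$, and $r^{-\mu}\Phi$ has a limit $\tilde A$. Denote this profile by $\tilde\Phi$ and fix the corresponding $\omega'$.

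\noindent\textbf{Step 3.} Let $\Phi_\rho$ solve \eqref{flat} with $\Phi_\rho(0)=\rho\ge0$. By Lemma \ref{lem:far}, the set of $\rho$ that give expanders is open in $[0,\infty)$, and the coefficient $A(\rho)$ of the trace is continuous on it. Let $[0,\rho_*)$ be its component containing $0$. By Step 1 and continuity, $|\Phi_\rho(1)|<k/2$ there. In particular $\rho_*\le\tilde\Phi(0)$. We claim that $A$ is unbounded on $[0,\rho_*)$.

Young's inequality gives $s_0I\le(1+s_0|a|^2r^{-2})\,rI'$. So $I(r)(r^2+s_0|a|^2)^{-s_0/2}$ is nondecreasing, and for an expander its limit is $|A|^2/4$. If $A$ were bounded, we would have $I\le C(1+r)^{s_0}$ for all $\rho<\rho_*$. This bound passes to $\Phi_{\rho_*}$ and makes that solution global. It also gives arbitrarily large points $r_0$ at which $|\Phi_{\rho_*}|+|\Phi_{\rho_*}'|\le Cr_0^{-m}$. By Lemma \ref{lem:far}(i), $\rho_*$ would give an expander, a contradiction.

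Since $A(0)=0$, there is $\rho<\rho_*$ with $|A(\rho)|=|\tilde A|$. After multiplication by a constant of modulus one, $\Phi_\rho$ has the same trace as $\tilde\Phi$. The two profiles differ at $r=1$.
\end{proof}

The positive part of the last theorem is known \cite{GiV}, and we recall its short proof.

\begin{theorem}\label{thm:nonunique}
If $p\le1+4/d$, weak solutions of \eqref{cgl} are determined by their initial data. If $p>1+4/d$, then for every $\alpha$ there is $\beta_0=\beta_0(\alpha,d,p)$ such that for $|\beta|\ge\beta_0$ and all $\Omega$, $R$, $g$ two different weak solutions start from some $u_0\in H$.
\end{theorem}
\begin{proof}
The space $L^\infty(0,T;H)\cap L^2(0,T;H_0^1)$ embeds in $L^{2+4/d}((0,T)\times\Omega)$. For two solutions with the same datum, the energy estimate for the difference and H\"older's inequality give
$$\|u-v\|_{L^{2+4/d}}^2\le C\big\|(1+|u|+|v|)^{p-1}\big\|_{L^{1+d/2}}\|u-v\|_{L^{2+4/d}}^2.$$
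If $p\le1+4/d$, the middle factor is small on short time intervals, and $u=v$. If $p>1+4/d$, apply Lemma \ref{lem:local} to the two expanders of Lemma \ref{lem:two}, with $u_0$ equal to their common trace. The resulting solutions differ by \eqref{close}.
\end{proof}

\end{document}
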